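\documentclass[12pt]{iopart}
\usepackage{iopams}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\re{\mathop{\rm Re}}
\newcommand\im{\mathop{\rm Im}}
\begin{document}

\title{Power-law exponent of the emptiness formation probability in the XXZ chain with negative anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The probability $P(n)$ that $n$ consecutive spins point down in the ground state of the XXZ chain is studied for $-1<\Delta<0$. We prove that $P(n)=C^{-n^2}n^{-\gamma+o(1)}$, with the values of $C$ and $\gamma$ conjectured by Korepin, Lukyanov, Nishiyama and Shiroishi. Developing the domain wall determinant along its lines turns a deformation of $P(n)$ into a two-component gas. The gas integral diverges at the physical point, which is reached by a reflection symmetry and by the spectral theory of the Ruijsenaars system.
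\end{abstract}

\section{Introduction}

The emptiness formation probability (EFP) of the Heisenberg chain has been studied since the paper \cite{KIEU}. In the critical regime it is given by a multiple integral \cite{JM,KMT,KMST1}; the thermodynamic limit involved in the derivation was justified in \cite{Koz}. Closed answers are known at the free fermion point $\Delta=0$ \cite{STN} and at $\Delta=1/2$, where the EFP is expressed through the number of alternating sign matrices \cite{RS,KMST2}.

For general anisotropy the rate of Gaussian decay was computed in \cite{KMST3} by a formal saddle point argument, in which sums are replaced by integrals inside a determinant. Korepin, Lukyanov, Nishiyama and Shiroishi \cite{KLNS} conjectured both this rate and the exponent of the power-law prefactor, and tested them numerically. Hydrodynamic approaches are developed in \cite{AK,AKh}. To our knowledge, the best rigorous result for general $\Delta$ is that of Crawford, Ng and Starr \cite{CNS}: the logarithm of the EFP lies between two negative multiples of $n^2$.

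In this paper we prove both formulae of \cite{KLNS} for all $-1<\Delta<0$. The Hamiltonian of the chain is
\begin{equation}
\sum_j\left(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y
+\Delta\,\sigma_j^z\sigma_{j+1}^z\right),\qquad
\Delta=\cos\zeta,\qquad \zeta=\pi\nu,
\end{equation}
and we assume throughout that $1/2<\nu<1$. The EFP $P(n)$ is the ground state expectation of $\prod_{j=1}^n(1-\sigma_j^z)/2$, in the limit of a long periodic chain of even length. Our result is that, as $n\to\infty$,
\begin{equation}\label{main}
\log P(n)=-n^2\log C-\gamma\log n+o(\log n),
\end{equation}
where
\begin{equation}\label{Cgamma}
\fl
\log C=\int_0^\infty\frac{\sinh\nu t\,\sinh(1-\nu)t}{\sinh t\,\cosh2\nu t}\,\frac{\rmd t}{t},
\qquad
\gamma=\frac1{12}+\frac{\nu^2}{3(1-\nu)}.
\end{equation}
The conjecture also asserts that $P(n)C^{n^2}n^\gamma$ has a limit. This we do not prove.

The multiple integral contains the partition function of the six-vertex model with domain wall boundary conditions, that is, the Izergin--Korepin determinant \cite{I}. Our starting point resembles a step in the work of Bogoliubov, Pronko and Zvonarev on boundary correlations in that model \cite{BPZ}. There one line of the determinant is rewritten by a partial fraction identity, and the determinant is then developed along this line. We expand every line in partial fractions. The development along rows gives a gas with positive interactions, while the development along columns gives a Macdonald operator.

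Both developments are obtained in Section 2. In Section 3 the gas is written as an average over the circular unitary ensemble, with two twist parameters. This average is estimated for real twists in Section 4 and for complex twists in Section 5. The Macdonald operator is used in Section 6, and the proof of (\ref{main}) is completed in Section 7. We write
\begin{equation}
\ell=\log n,\qquad \tau=\frac1{1-\nu},\qquad
\lambda_{jk}=\lambda_j-\lambda_k,\qquad \Sigma\lambda=\sum_{j=1}^n\lambda_j,
\end{equation}
and denote by $c$ positive constants which may change from line to line.

\section{Development of the determinant}

Let ${\sf a}(\lambda)=\sinh(\lambda+\rmi\zeta/2)$ and ${\sf b}(\lambda)=\sinh(\lambda-\rmi\zeta/2)$. Define
\begin{equation}\label{Z}
\fl
Z_\theta(\lambda;\xi)=
\frac{\prod_{j,k}{\sf a}(\lambda_j-\xi_k)\,{\sf b}(\lambda_j-\xi_k)}
{\prod_{j<k}\sinh\lambda_{jk}\,\sinh\xi_{jk}}\,
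{\det}_n\,\phi_\theta(\lambda_j-\xi_k),\qquad
\phi_\theta=\frac{\rmi\rme^{\rmi\theta}}{\sf a}-\frac{\rmi\rme^{-\rmi\theta}}{\sf b}.
\end{equation}
The partial fraction identity $\phi_{\zeta/2}(\lambda)=\rme^{-\lambda}\sin\zeta/({\sf ab})$ shows that $\rme^{\Sigma\lambda-\Sigma\xi}Z_{\zeta/2}$ is the domain wall partition function, up to a constant factor. Put
\begin{equation}
\fl
p(\lambda)=\frac{\sinh(\lambda/\nu)}{\sinh\lambda},\qquad
d(\lambda)=\frac{\sinh^2\lambda}{\sinh^2\lambda+\sin^2\zeta},\qquad
\mu(\lambda)=\prod_{j<k}p(\lambda_{jk})\,d(\lambda_{jk}),
\end{equation}
\begin{equation}\label{T}
T_n(\theta,\alpha)=\frac{\nu^{-n(n-1)/2}}{n!\,(2\zeta\sin\zeta)^n}
\int_{\R^n}\frac{\rme^{\alpha\Sigma\lambda}\,Z_\theta(\lambda;0)\,\mu(\lambda)}
{\prod_j\cosh^n(\lambda_j/\nu)}\,\rmd^n\lambda .
\end{equation}
The multiple integral for the EFP, see formulae (2.1) and (2.2) of \cite{KMST3}, reads
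\begin{equation}\label{PT}
P(n)=T_n(\zeta/2,1).
\end{equation}
This is the only fact about the spin chain that we use.

The function $Z_\theta(\lambda;0)$ is a Laurent polynomial in each $\rme^{\lambda_j}$, with exponents between $-n$ and $n$. Hence (\ref{T}) converges for $|\re\alpha|<1/\nu-1$. For $\rme^{\Sigma\lambda}Z_{\zeta/2}(\lambda;0)$ the exponents lie between $1-n$ and $n-1$, and this function is invariant under $\lambda\to-\lambda$. Therefore $T_n(\zeta/2,\alpha)$ is analytic in the wider strip $|\re\alpha-1|<1/\nu$, is bounded on its closed substrips, and satisfies
\begin{equation}\label{refl}
T_n(\zeta/2,\alpha)=T_n(\zeta/2,2-\alpha).
\end{equation}

Each row of the determinant in (\ref{Z}) is the sum of two rows of Cauchy type, and the same is true of each column. Label the two terms by $\eps=\pm1$. Developing along all rows and evaluating the Cauchy determinants, one gets
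\begin{equation}\label{rows}
\fl
Z_\theta=\sum_{\eps}\rme^{\rmi\theta\Sigma\eps}
\prod_{j<k}\eps_j\eps_k\frac{\sinh(\lambda_{jk}+\rmi\zeta\eps_{jk}/2)}{\sinh\lambda_{jk}}
\prod_{j,k}\sin\bigl(\zeta/2+\rmi\eps_j(\lambda_j-\xi_k)\bigr).
\end{equation}
The development along all columns gives
\begin{equation}\label{cols}
\fl
Z_\theta=\sum_{\eps}\rme^{\rmi\theta\Sigma\eps}
\prod_{j<k}\eps_j\eps_k\frac{\sinh(\xi_{jk}-\rmi\zeta\eps_{jk}/2)}{\sinh\xi_{jk}}
\prod_{j,k}\sin\bigl(\zeta/2+\rmi\eps_k(\lambda_j-\xi_k)\bigr).
\end{equation}

Let $|\re\alpha|<1/\nu-1$. Substitute (\ref{rows}) in (\ref{T}), and in each term shift all contours simultaneously, $\lambda_j\to\lambda_j+\rmi\eps_j\zeta/2$. The factors of pairs with $\eps_j=\eps_k$ do not change. The one-body factors, and the factors of pairs with $\eps_j=-\eps_k=\eps$, transform as
\begin{equation}
\frac{\sin(\zeta/2+\rmi\eps\lambda)}{\cosh(\lambda/\nu)}\to\frac1{p(\lambda)},\qquad
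-\frac{\sinh(\lambda_{jk}/\nu)}{\sinh(\lambda_{jk}-\rmi\eps\zeta)}\to p(\lambda_{jk}).
\end{equation}
The denominators vanish only at the end of the shift, and there the numerators vanish too. The integrand decays exponentially all along. Thus
\begin{eqnarray}\label{gas}
\fl
T_n(\theta,\alpha)=\frac{\nu^{-n(n-1)/2}}{n!\,(2\zeta\sin\zeta)^n}
\sum_\eps\rme^{\rmi(\theta+\alpha\zeta/2)\Sigma\eps}
\nonumber\\ \times
\int_{\R^n}\rme^{\alpha\Sigma\lambda}\,
\frac{\prod_{j<k}p(\lambda_{jk})}{\prod_jp(\lambda_j)^n}
\prod_{j<k,\ \eps_j=\eps_k}d(\lambda_{jk})\,\rmd^n\lambda .
\end{eqnarray}
Apart from the two exponential twists, the integrand is positive. Note that for $\Delta<0$ these integrals diverge at the physical value $\alpha=1$.

We shall need one property of the sum over $\eps$. For distinct real $\lambda_j$, the Hermitian matrix $A_{jk}=\rmi\sin\zeta/\sinh(\lambda_{jk}+\rmi\zeta)$ has the principal minors $\det A_I=\prod_{j<k\in I}d(\lambda_{jk})$, so it is positive definite. Borcea and Br\"and\'en proved that for every positive definite $A$ the polynomial $\sum_Iz^{|I|}\det A_I\det A_{I^c}$ has only real zeros \cite{BB}. They are negative, since the coefficients are positive. At $z=\rme^{2\rmi\Theta}$ the modulus of the polynomial is therefore nonzero and nonincreasing for $0\le\Theta<\pi/2$. The sum $\sum_\eps\rme^{\rmi\Theta\Sigma\eps}\prod d(\lambda_{jk})$ has this modulus, and is real by the symmetry $\eps\to-\eps$. Consequently,
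\begin{equation}\label{mono}
T_n(\Theta,0)\ \mbox{is positive and nonincreasing for}\ 0\le\Theta<\pi/2 .
\end{equation}

\section{Formulation through the circular unitary ensemble}

Put $\lambda=2\nu u$ and regard $a=(u,\eps)$ as a point on one of two lines. For a function $f=f_+(u)+\eps f_-(u)$ we call $f_\pm$ its two components; the components of a kernel $f_+(u-u')+\eps\eps'f_-(u-u')$ are defined in the same way. Let
\begin{equation}
w_s(a,a')=2\cosh s(u-u')-2\eps\eps',\qquad
\sigma(\rmd a)=\frac{\rmd u}{2\pi\cosh u}.
\end{equation}
The map $\tan(\vartheta/2)=\eps\rme^u$ sends the two lines to the unit circle and $\sigma$ to the uniform probability measure. The circular unitary ensemble (CUE) of $n$ points has the density
\begin{equation}\label{cue}
\frac1{n!\,(2\pi)^n}\prod_{j<k}w_1(a_j,a_k)\prod_j\cosh^{-n}u_j .
\end{equation}
Its expectation is denoted by $\E$. Let $X=\sum_j\delta_{a_j}-n\sigma$, and let $X_+$, $X_-$ be the sum and the difference of the restrictions of $X$ to the two lines.

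Denote by $\Phi(a,a')$ the pair weight in (\ref{gas}), equal to $pd$ for $\eps=\eps'$ and to $p$ otherwise. One has $p^2(\lambda)d(\lambda)=|p(\lambda+\rmi\zeta)|^2$. The function $\log|p|$ is harmonic in the strip $|\im\lambda|<\zeta$, and $\sigma$ is the harmonic measure of this strip seen from its centre. Using also the mean value property on the circle, we obtain
\begin{equation}\label{equil}
\fl
\int\log\Phi(a,a')\,\sigma(\rmd a')=\log p(2\nu u),\qquad
\int\log w_1(a,a')\,\sigma(\rmd a')=\log(2\cosh u).
\end{equation}

Next we need Fourier transforms in $u$. Put $y=\pi k/2$. For $k\ne0$ the components of $-\log w_s$ have the transforms
\begin{equation}
e^s_+(k)=\frac\pi k\coth\frac ys,\qquad e^s_-(k)=\frac\pi k\tanh\frac ys,
\end{equation}
and we write $e_\pm=e^1_\pm$. The transform of $-\log p(2\nu u)$ is $(\pi/k)[\coth(y/2)-\coth(y/2\nu)]$. For the components of $-\log\Phi$ it is multiplied by $\cosh y$ and by $\cosh y-1$. The results are $r_\pm e_\pm$, where
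\begin{equation}\label{r}
r_+=1-\frac{\sinh[(2\nu-1)y/2\nu]}{\sinh(y/2\nu)},\qquad
r_-=\frac{r_+\cosh y}{1+\cosh y}.
\end{equation}
Since $\nu>1/2$, we have $0<r_\pm<1$. Moreover, $r_+(0)=2/\tau$, $r_-(0)=1/\tau$, and $1-r_\pm$ decay exponentially.

Divide the integrand of (\ref{gas}) by (\ref{cue}). The kernel $\log(\Phi/w_1)$ is smooth, with the value $\log(4\nu/\sin^2\zeta)$ on the diagonal. After the diagonal terms are included in the sum over pairs, the constant prefactor becomes $\nu^{-n^2/2}$. Now substitute $\sum\delta_{a_j}=n\sigma+X$. By (\ref{equil}) the terms linear in $X$ vanish. Since $\int\log\cosh u\,\rmd\sigma=\log2$, the terms of order $n^2$ add up to $-\frac12n^2\int\log[\nu p(2\nu u)]\,\rmd\sigma$. The $u$-marginal of $\sigma$ has the Fourier transform $1/\cosh y$, so this is $-n^2\log C$. We arrive at the exact formula
\begin{equation}\label{TF}
\fl
T_n(\theta,\alpha)=C^{-n^2}F_n\bigl(\rmi\theta+\rmi\alpha\zeta/2,\,2\nu\alpha\bigr),\qquad
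F_n(h,\beta)=\E\exp\bigl(Q+h\Sigma\eps+\beta\Sigma u\bigr),
\end{equation}
valid for $|\re\beta|<2/\tau$. Here
\begin{equation}\label{Q}
Q={\cal E}[1-r],\qquad
{\cal E}[q]=\frac1{4\pi}\sum_\pm\int q_\pm(k)\,e_\pm(k)\,|\hat X_\pm(k)|^2\,\rmd k .
\end{equation}

Let $f$ be a real bounded function with Fourier coefficients $f_m$ on the circle. By conformal invariance of the Dirichlet integral,
\begin{equation}
\|f\|^2\equiv\sum_m|m||f_m|^2=\sum_\pm\int\frac{|\hat f_\pm(k)|^2}{e_\pm(k)}\,\frac{\rmd k}{2\pi},
\end{equation}
where $\hat f_+$ is defined through the derivative of $f_+$. If this norm is finite, the formula of Geronimo--Case and Borodin--Okounkov \cite{BO} states that $\E\,\rme^{X(f)}=\rme^{\|f\|^2/2}\det(1-{\sf H})$. Here $0\le{\sf H}\le1$ and $\Tr{\sf H}=\sum_{m>n}(m-n)|b_m|^2$, where $b=\rme^{\pm\rmi\tilde f}$ and $\tilde f$ is the conjugate function. Hence
\begin{equation}\label{szego}
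1-\frac1n\sum_m m^2|f_m|^2\le\rme^{-\|f\|^2/2}\,\E\,\rme^{X(f)}\le1 .
\end{equation}

\section{Real twists}

Let $q_\pm$ be even continuous functions with $0\le q_\pm<1$ and $q_\pm=O(|k|^{-6})$, and let $\beta$ be real with $|\beta|<1-q_+(0)$. In this Section we prove that for every $\delta>0$, all large $n$ and all real $h$,
\begin{equation}\label{upper}
\log\E\exp\bigl({\cal E}[q]+h\Sigma\eps+\beta\Sigma u\bigr)
\le\bigl[\Lambda_q(h,\beta)+\delta(1+h^2)\bigr]\ell,
\end{equation}
where
\begin{equation}
\fl
\Lambda_q(h,\beta)=-\sum_\pm\int\log(1-q_\pm)\frac{\rmd k}{2\pi}
+\frac{2h^2}{\pi^2(1-q_-(0))}+\frac{\beta^2}{2(1-q_+(0))}.
\end{equation}
Writing $\Lambda=\Lambda_{1-r}$, we also prove that
\begin{equation}\label{zero}
F_n(0,0)=n^{\Lambda(0,0)+o(1)}.
\end{equation}

Let us first evaluate $\Lambda$. For $y>0$ we have $r_+=(1+\rme^{-y})(1-\rme^{y-y/\nu})/(1-\rme^{-y/\nu})$, so that $\int_0^\infty\log r_+\,\rmd y=\pi^2/12-\pi^2\tau\nu^2/6$. Also $\int_0^\infty\log(r_-/r_+)\,\rmd y=-\pi^2/8$. This gives
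\begin{equation}\label{Lambda}
\Lambda(h,\beta)=-\frac1{12}+\tau\left(\frac{2\nu^2}3+\frac{2h^2}{\pi^2}+\frac{\beta^2}4\right).
\end{equation}

Put $H(t)=X_+((-\infty,t])$. If real even functions $G_\pm$ satisfy $\hat G_+^2=k^2e_+q_+$ and $\hat G_-^2=e_-q_-$, then
\begin{equation}
{\cal E}[q]=\frac12\int\bigl(Y_+^2+Y_-^2\bigr)\rmd t,\qquad Y_+=G_+*H,\qquad Y_-=G_-*X_- .
\end{equation}
In proving (\ref{upper}) we may assume that $G_\pm$ are Lipschitz and supported in some interval $[-\rho,\rho]$. Indeed, approximate the nonnegative roots $\hat G_\pm$ within $\eta/(1+k^2)$ by transforms of even smooth functions with compact support. Then add $c\eta(1-|u|)_+^2$, whose transform is comparable to $\eta/(1+k^2)$. This increases $q$, and hence ${\cal E}[q]$, and the change of $q$ tends to zero with $\eta$ uniformly and in $L^1$.

Let ${\cal E}_L$ be the part of the integral over $|t|\le L$. Write $Y_\pm(t)=X(g_{\pm,t})$. Then $\exp{\cal E}_L$ is the average of $\rme^{X(f)}$ over the real Gaussian field
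\begin{equation}\label{HS}
f=\sum_\pm\int_{-L}^Lg_{\pm,t}\,\rmd W_\pm(t),
\end{equation}
where $W_\pm$ are independent Brownian motions. The norm $\|f\|^2$ is a quadratic form of the white noise. Its operator $\sf T$ is the convolution with symbols $q_\pm$, truncated to $[-L,L]$. For a fixed function $\varphi$ we apply (\ref{szego}) to $f+\varphi$ and integrate over $W_\pm$. We find
\begin{equation}\label{gauss}
\fl
\log\E\,\rme^{{\cal E}_L+X(\varphi)}\le
-L\sum_\pm\int\log(1-q_\pm)\frac{\rmd k}{2\pi}
+\frac12\sum_\pm\int\frac{|\hat\varphi_\pm|^2}{(1-q_\pm)e_\pm}\,\frac{\rmd k}{2\pi}.
\end{equation}
The first term bounds $-\frac12\log\det(1-{\sf T})$, by convexity. For the second term we used that the covariance of $f$, as an operator for the norm $\|\cdot\|$, is at most the multiplier $q$.

It remains to control the particles far from the origin. Fix $\epsilon>0$ and put $\ell_1=(1+\epsilon)\ell$, $\ell_2=(1+2\epsilon)\ell$. Let $J$ be the number of particles with $|u_j|>\ell_1$. Let $J(t)$ count the particles to the right of $t$ if $t>0$, and to the left of $t$ if $t<0$. Put
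\begin{equation}
I=\int_{|t|>\ell_2}J(t)^2\,\rmd t,\qquad
\Xi=\sum_j\rme^{\min(|u_j|,\ell_1)-\ell_2}.
\end{equation}
Let $\varphi_+$ equal $\beta u$ on $[-\ell_2,\ell_2]$ and be continued by constants, and let $\varphi_-=h\min(1,(\ell_2-|u|)_+)$. Both $|Y_-(t)|$ and $|Y_+(t)-\hat G_+(0)H(t)|$ are at most $c$ times the total variation of $X$ over $|u-t|\le\rho$. Also $\hat G_+(0)^2=2q_+(0)$, and $J(t)\le J(t)^2$. So for large $n$ the exponent in (\ref{upper}) does not exceed
\begin{equation}\label{split}
{\cal E}_{\ell_2-\rho}+X(\varphi)+\bigl(q_+(0)+|\beta|\bigr)I+c(J+1)^2+h^2 .
\end{equation}

We remove the term with $I$ by a change of variables which stretches the half-lines $|u|>\ell_2$ by the factor $\kappa_0=1/(1-q_+(0)-|\beta|)$. It multiplies $I$ by $\kappa_0$ and preserves the other terms in (\ref{split}). Its Jacobian is at most $\kappa_0^J$. Density (\ref{cue}) is proportional to
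\begin{equation}
\exp\Bigl(-\int J(t)^2\rmd t\Bigr)\prod_{j<k}\bigl(1-\eps_j\eps_k\rme^{-|u_{jk}|}\bigr)^2
\prod_j\bigl(1+\rme^{-2|u_j|}\bigr)^{-n}.
\end{equation}
The first factor is multiplied by $\rme^{-(\kappa_0-1)I}$, which cancels the term with $I$ exactly. A pair with both particles beyond $\ell_1$ gains at most a factor $\kappa_0^2$. All other pairs together gain at most $\rme^{cJ\Xi}$, and the last product gains at most $\rme^J$. Hence the expectation in (\ref{upper}) is at most
\begin{equation}\label{after}
\E\exp\bigl({\cal E}_{\ell_2-\rho}+X(\varphi)+c(J+1)^2+\Xi^2+h^2\bigr).
\end{equation}

For every fixed $c$, the expectations of $\rme^{cJ^2}$ and $\rme^{c\Xi^2}$ stay bounded as $n\to\infty$. For $\Xi$ this follows from (\ref{szego}), since $\Xi$ is a linear statistic whose mean and norm tend to zero. For $J$ we use the $m$-point function of the CUE, which is the sum of $|\det\rme^{\rmi k_a\vartheta_b}|^2$ over $0\le k_1<\dots<k_m<n$. Each determinant is a Vandermonde determinant times a Schur function of modulus at most $n^{m(m-1)/2}$. Thus an arc of length $\iota$ contains $m$ or more points with probability at most $(n\iota)^{m^2}$. The set $|u|>\ell_1$ consists of two arcs with $n\iota\le4n^{-\epsilon}$, and the claim follows.

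Apply the H\"older inequality to (\ref{after}), with an exponent close to one for the first two terms, and use (\ref{gauss}) for them. The measures $k^2|\hat\varphi_+|^2\rmd k/2\pi$ and $|\hat\varphi_-|^2\rmd k/2\pi$ concentrate at $k=0$, with masses asymptotic to $2\ell_2\beta^2$ and $2\ell_2h^2$. At this point $k^2e_+=2$ and $e_-=\pi^2/2$. Taking $\epsilon$ small, we obtain (\ref{upper}).

Let us turn to the lower bound in (\ref{zero}). Denote by $\hat G^0_\pm$ the positive roots which correspond to $q=1-r$; they are bounded below by decaying exponentials. By Bernstein's approximation theorem, polynomial multiples of $\rme^{-k^2}/\hat G^0_\pm$ are uniformly dense among continuous functions vanishing at infinity. So we can choose $\hat G_\pm$ to be even polynomials times $\rme^{-k^2}$ in such a way that $q\le1-r$, and $\Lambda_q(0,0)$ is as close to $\Lambda(0,0)$ as we wish. Take $L=(1-\epsilon)\ell$. Then $Q\ge{\cal E}_L$.

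The functions $G_\pm$ now have Gaussian tails, so the sum $\sum m^2|f_m|^2$ is at most $c\rme^{|t|}$ for $f=g_{\pm,t}$. After the white noise is weighted by $\rme^{\|f\|^2/2}$, its covariance is $(1-{\sf T})^{-1}\le c$. The left inequality in (\ref{szego}) therefore gives
\begin{equation}
F_n(0,0)\ge\det(1-{\sf T})^{-1/2}\,(1-cn^{-\epsilon}).
\end{equation}
By Kac's theorem \cite{Kac}, $\log\det(1-{\sf T})\sim2L\sum_\pm\int\log(1-q_\pm)\,\rmd k/2\pi$. This proves (\ref{zero}).

\section{Complex twists}

Let $h=h'+\rmi\Theta$ and $\beta=\beta'+\rmi s$, with $|\Theta|<\pi/2$ and $|\beta'|<2/\tau$. The aim of this Section is the bound
\begin{equation}\label{osc}
|F_n(h,\beta)|\le F_n(h',\beta')\;n^{-2\tau\Theta^2/\pi^2-\tau s^2/4+o(1)} .
\end{equation}
Together with (\ref{upper}) it gives
\begin{equation}\label{complex}
|F_n(h,\beta)|\le n^{\re\Lambda(h,\beta)+o(1)} .
\end{equation}
The method is to write the gas as a mixture of determinantal ensembles, and to estimate the oscillating average in each of them. We take $w_\tau$, rather than $w_1$, as the reference interaction, because $e^\tau_-(0)=r_-(0)e_-(0)$. With this choice the phase $\Theta$ is not renormalized by the remaining interaction.

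The kernel $R=\log(\Phi/w_\tau)$ has the Fourier components $e^\tau_\pm-r_\pm e_\pm$. They are nonnegative. For the upper sign, $r_+e_+\le e_+\le e_+^\tau$. For the lower sign, put $A=y/2$ and $A'=(1-\nu)y/2\nu$, with $y>0$. Then
\begin{equation}
\frac k\pi\,r_-e_-=\frac2{\coth A+\coth A'}\le\tanh\frac{2AA'}{A+A'}=\frac k\pi\,e^\tau_- ,
\end{equation}
by convexity of $\coth(1/x)$. So there is a real centred Gaussian field $f$ such that $X(f)$ has the variance $2Q^\tau\equiv\int\!\!\int R\,\rmd X\rmd X$. The processes $f_+'$ and $f_-$ are stationary and smooth. Note also that
\begin{equation}\label{Rinf}
R_+(u)=-(\tau-2/\tau)|u|+{\rm const}+o(1),\qquad |u|\to\infty .
\end{equation}

Let $\hat\E$ be the expectation over $f$ and the particles with the density
\begin{equation}\label{tilt}
F_n(h',\beta')^{-1}\exp\bigl(X(f)+Q-Q^\tau+h'\Sigma\eps+\beta'\Sigma u\bigr)
\end{equation}
relative to the product of the Gaussian law and the CUE. Denote by $\langle\cdot\rangle_f$ the conditional expectation given $f$. Put $x=\eps\rme^{\tau u}$ and $f_*=f+h'\eps+\beta'u$. By (\ref{equil}), the conditional density of the particles on the $x$-axis is proportional to
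\begin{equation}\label{OP}
\fl
\prod_{j<k}(x_j-x_k)^2\prod_jV(x_j),\qquad
V(x)=\exp\Bigl(f_*(x)-2n\int\log|x-x'|\,\sigma(\rmd x')\Bigr).
\end{equation}
This ensemble is determinantal. Its kernel $\sf K$ is the orthogonal projection in $L^2(\R)$ onto the span of $x^j\sqrt V$, $0\le j<n$.

Fix $\epsilon>0$ and put $L=(1-\epsilon)\ell$. Let $\varrho$ be the signed measure with the masses $\pm\tau s/8$ at $u=\pm L$ on each of the two lines. Averaging $\rme^{X(f)-\rmi\varrho(f)}$ over $f$ yields $\exp[Q^\tau-\rmi X(R*\varrho)-\frac12\varrho(R*\varrho)]$. Hence
\begin{equation}\label{shift}
\fl
|F_n(h,\beta)|\le F_n(h',\beta')\,\rme^{\varrho(R*\varrho)/2}\;
\hat\E\,\Bigl|\Bigl\langle\prod_jU(x_j)\Bigr\rangle_f\Bigr|,\qquad
U=\rme^{\rmi(\Theta\eps+su+R*\varrho)} .
\end{equation}
Put $k_1=\tau s/2$. By (\ref{Rinf}), uniformly for $|u|\le L-\sqrt\ell$,
\begin{equation}\label{U}
\fl
U=|x|^{\rmi k_1}\rme^{\rmi\Theta\,{\rm sgn}\,x}+o(1),\qquad
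\mbox{and}\qquad
\case12\varrho(R*\varrho)=\case12\tau k_1^2L-\case14\tau s^2L+O(1).
\end{equation}
Call an event negligible if its probability decays faster than any power of $n$. To obtain (\ref{osc}) it suffices to show that, outside a negligible set of fields $f$,
\begin{equation}\label{quenched}
\log\Bigl|\Bigl\langle\prod_jU(x_j)\Bigr\rangle_f\Bigr|
\le-2\tau L\left(\frac{\Theta^2}{\pi^2}+\frac{k_1^2}4\right)+o(\ell).
\end{equation}

We begin with a priori bounds. Consider the event $\Omega$ that $|X|\le\ell^2$ on every interval of each line, that no particle has $|u|>\ell^2$, and that $f_+'$, $f_-$ and their first ten derivatives are bounded by $\ell^2+|u|$ everywhere. Under the product measure the complement of $\Omega$ is negligible. For the field this is the Gaussian tail bound. For the particles it follows from Bernstein's inequality, since the number of CUE points in an arc is a sum of independent Bernoulli variables with variance $O(\ell)$. Next, $F_n(h',\beta')\ge1$ by Jensen's inequality. The $p$-th moment of (\ref{tilt}) is thus at most $\E\exp[pQ+(p^2-p)Q^\tau+ph'\Sigma\eps+p\beta'\Sigma u]$. For $p>1$ close to one this is at most $n^c$, by (\ref{upper}). So negligible events remain negligible under $\hat\E$.

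Now we compare $\sf K$ with a sine kernel. Let $O(z)$ be the outer function in the upper half-plane with the boundary values $\sqrt V\rme^{\rmi N}$. Up to a constant,
\begin{equation}
N(x)=\pi n\,\sigma((-\infty,x])+\case12({\cal H}f_*)(x),
\end{equation}
where $\cal H$ is the Hilbert transform, regularized at infinity. The functions $z^jO(z)$, $j<n$, belong to the Hardy space $H^2$. Therefore $\rme^{\rmi N}H^2$ and its complex conjugate are orthogonal to the range of $\sf K$. Let $\Pi$ be the projection onto $H^2$, let $\Pi^\perp=1-\Pi$, and put
\begin{equation}\label{S}
\fl
{\sf P}_+=\rme^{\rmi N}\Pi\,\rme^{-\rmi N},\qquad
{\sf P}_-=\rme^{-\rmi N}\Pi^\perp\rme^{\rmi N},\qquad
{\sf S}=1-{\sf P}_+-{\sf P}_- .
\end{equation}
The kernel of $\sf S$ is $\sin(N(x)-N(x'))/\pi(x-x')$, and ${\sf KS}={\sf SK}={\sf K}$. Consequently, as in Lubinsky's comparison of reproducing kernels \cite{Lub},
\begin{equation}\label{deficit}
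\int({\sf S}-{\sf K})(x,x')^2\,\rmd x'=\int{\sf S}(x,x')^2\,\rmd x'-{\sf K}(x,x).
\end{equation}

Fix a large number $B$. Inside the region $|u|\le L-\sqrt\ell$ choose $(2\tau L/B)(1+o(1))$ disjoint blocks of the form $\rme^{\tau t}\le|x|\le\rme^{\tau t+B}$. For a given block we rescale $x$ by $\rme^{\tau t}$. Let $\varphi\ge0$ be a fixed smooth even function with compact support in $\R\setminus\{0\}$, equal to one on the rescaled block. We claim that both terms on the right of (\ref{deficit}), integrated against $\varphi$, are equal to $\int\varphi N'\,\rmd x/\pi+o(1)$, uniformly over the blocks.

Consider the first term, for a field which satisfies the bounds in $\Omega$. On the support of $\varphi$ the derivative $N'$ is comparable to $\bar n=n\rme^{-|t|}\ge n^\epsilon$, and the higher derivatives are $O(\bar n)$. By repeated integration by parts, the Fourier transform of $\varphi\rme^{2\rmi N}$ at frequencies $\omega\le0$ is $O((\bar n+|\omega|)^{-4})$, and
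\begin{equation}\label{nonstat}
\bigl|\partial_x\Pi^\perp(\varphi\rme^{2\rmi N})\bigr|\le\frac c{\bar n\,(1+x^2)} .
\end{equation}
With $|\partial|=-\rmi\partial_x(1-2\Pi^\perp)$, the explicit kernel of $\sf S$ gives
\begin{equation}
\fl
\int\!\!\int\varphi(x)\,{\sf S}(x,x')^2\,\rmd x'\rmd x
=\frac1{2\pi}\re\int\rme^{-2\rmi N}|\partial|(\varphi\rme^{2\rmi N})\,\rmd x
=\frac1\pi\int\varphi N'\,\rmd x+O(\bar n^{-1}).
\end{equation}

For the second term we use a loop equation, following Johansson \cite{Joh}. Put $j=-{\cal H}\varphi/2\pi$. Integrate by parts in (\ref{OP}) along the vector field $A(x)=j(x)/n\sigma(x)$, where $\sigma(x)$ is the density of $\sigma$. Substituting $\sum\delta_{x_k}=n\sigma+X$ and using $2\pi{\cal H}j=\varphi$, we find
\begin{equation}\label{loop}
\fl
\langle X(\varphi)\rangle_f=\int j\,\partial_xf_*\,\rmd x+\langle{\cal R}\rangle_f,\qquad
{\cal R}=X(A\,\partial_xf_*)+\int\!\!\int\frac{A(x)-A(x')}{x-x'}\,\rmd X\rmd X .
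\end{equation}
The function $j$ is odd and is $O(1/x)$ at infinity, so the first integral equals $\int\varphi\,({\cal H}f_*)'\,\rmd x/2\pi$. In the variable $u$ the function $j$ and its derivatives are $O(\rme^{-\tau|u-t|})$. Hence $v=A/\tau x$ and its $u$-derivatives are $O(\rme^{|t|}/n)=O(n^{-\epsilon})$. We have $A\partial_xf_*=v\partial_uf_*$, and
\begin{equation}
\frac{A(x)-A(x')}{x-x'}=\frac\tau2\left[v(u)+v(u')+\bigl(v(u)-v(u')\bigr)\frac{x+x'}{x-x'}\right].
\end{equation}
The last fraction is $\coth$ or $\tanh$ of $\tau(u-u')/2$. So this kernel and its derivatives in $u,u'$ are also $O(n^{-\epsilon})$. Integrating by parts against the counting functions over $|u|\le\ell^2$, we get ${\cal R}=O(n^{-\epsilon}\ell^8)$ on $\Omega$. The moments of $\cal R$ grow polynomially in $n$, so the contribution of the complement of $\Omega$ to $\hat\E|{\cal R}|$ decays faster than any power. By Markov's inequality, outside a negligible set of fields, $|\langle{\cal R}\rangle_f|\le n^{-\epsilon/2}$ for all blocks. Since $\int\varphi(x){\sf K}(x,x)\,\rmd x=n\sigma(\varphi)+\langle X(\varphi)\rangle_f$, the claim is proved.

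By (\ref{deficit}), the Hilbert--Schmidt norm of ${\sf S}-{\sf K}$ restricted to a block tends to zero. We exploit this by means of wave packets, in the spirit of \cite{LW}. The average in (\ref{quenched}) is the determinant of ${\sf K}U{\sf K}$ on the range of $\sf K$. Its squared modulus is $\det(1-{\sf K}\bar U{\sf K}^\perp U{\sf K})$, where ${\sf K}^\perp=1-{\sf K}$. By Hadamard's inequality, for any orthonormal functions $\psi_i$,
\begin{equation}\label{had}
\Bigl|\Bigl\langle\prod_jU(x_j)\Bigr\rangle_f\Bigr|^2
\le\prod_i\bigl(1-\|{\sf K}^\perp U{\sf K}\psi_i\|_2^2\bigr).
\end{equation}

After the Mellin transform on the two half-axes, $\Pi$ and $\Pi^\perp$ become the projections in $\mathbb C^2$ onto the vectors
\begin{equation}
\omega_\pm(k)=(2\cosh\pi k)^{-1/2}\bigl(\rme^{\pm\pi k/2},\,\mp\rmi\rme^{\mp\pi k/2}\bigr).
\end{equation}
These vectors correspond to the functions $(x\pm\rmi0)^{-1/2+\rmi k}$. Let $b^\pm_k$ be the function $B^{-1/2}|x|^{-1/2+\rmi k}\omega_\pm(k)$ restricted to the block. Take $k\in(2\pi/B)\mathbb Z$ with $|k|\le k_0$, where $k_0$ is fixed. As $B\to\infty$, the norms of $\Pi b^-_k$ and $\Pi^\perp b^+_k$ tend to zero uniformly. For $U_0=|x|^{\rmi k_1}\rme^{\rmi\Theta\,{\rm sgn}\,x}$, the squared norms of $\Pi U_0b^-_k$ and $\Pi^\perp U_0b^+_k$ tend uniformly to
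\begin{equation}
\varpi(k)=\frac{\sinh^2(\pi k_1/2)+\sin^2\Theta}{\cosh\pi k\,\cosh\pi(k+k_1)}<1 .
\end{equation}

In (\ref{had}) we use the functions $\rme^{\rmi N}b^-_k$ and $\rme^{-\rmi N}b^+_k$, for all blocks. Different blocks are disjoint. Within a block these functions are orthonormal up to $o(1)$ as $n\to\infty$, because $\rme^{2\rmi N}$ oscillates, and the Gram--Schmidt process changes them by $o(1)$. Let $\psi=\rme^{\rmi N}b^-_k$. From ${\sf K}^\perp={\sf S}-{\sf K}+{\sf P}_++{\sf P}_-$ we get
\begin{equation}
\|{\sf K}^\perp\psi\|_2\le o(1)+\|\Pi b^-_k\|_2+\|\Pi^\perp(\rme^{2\rmi N}b^-_k)\|_2 .
\end{equation}
The last term is $o(1)$, as one sees by approximating $b^-_k$ with smooth functions. Since ${\sf K}^\perp\ge{\sf P}_+$, it follows from (\ref{U}) that
\begin{equation}
\|{\sf K}^\perp U{\sf K}\psi\|_2\ge\|\Pi U_0b^-_k\|_2-\|\Pi b^-_k\|_2-o(1).
\end{equation}
The second family is treated in the same way, with ${\sf P}_-$ in place of ${\sf P}_+$. Finally,
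\begin{equation}
\fl
\int\log(1-\varpi)\,\rmd k
=\int\log\frac{\cosh^2\pi(k+k_1/2)-\sin^2\Theta}{\cosh\pi k\,\cosh\pi(k+k_1)}\,\rmd k
=-\frac{2\Theta^2}\pi-\frac{\pi k_1^2}2 .
\end{equation}
Each block thus contributes $-B(\Theta^2/\pi^2+k_1^2/4)$ to the left side of (\ref{quenched}), up to an arbitrarily small multiple of $B$ when $k_0$ and then $B$ are chosen large. This proves (\ref{quenched}). Inserting it in (\ref{shift}) and letting $\epsilon\to0$, we get (\ref{osc}).

\section{Spectral representation}

In this Section we show that $T_n(\zeta/2,\alpha)$ cannot be abnormally small at $\alpha=1$. Namely, for some $c$ independent of $n$ and all sufficiently small real $s$,
\begin{equation}\label{holder}
0\le T_n(\zeta/2,1+\rmi s)\le P(n)^{1-c|s|}\,T_n(0,0)^{c|s|}.
\end{equation}
The proof rests on the column development (\ref{cols}). That domain wall determinants arise from the action of Macdonald operators on Cauchy kernels is known, see \cite{War}.

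Let $S(z)$ be the double sine function with the periods $2\zeta$ and $\pi$. It satisfies $S(z)S(\pi+2\zeta-z)=1$ and
\begin{equation}
S(z)=2\sin z\;S(z+2\zeta)=2\sin(z/2\nu)\,S(z+\pi).
\end{equation}
Put $g=\pi-\zeta$ and $S_a(y)=1/[S(a+\rmi y)S(a-\rmi y)]$, and define
\begin{equation}
K=S_{3\zeta/2},\qquad \kappa=S_{g/2},\qquad m=S_{g/2+\zeta},\qquad
K(\lambda,\xi)=\prod_{j,k}K(\lambda_j-\xi_k).
\end{equation}
The functional equations give
\begin{eqnarray}
\mu(\lambda)=\prod_{j\ne k}\frac{S(\rmi\lambda_{jk})}{S(\rmi\lambda_{jk}+g)},\qquad
K(\lambda)K(\lambda-\rmi\eps\zeta)=\frac{\sin(\zeta/2+\rmi\eps\lambda)}{\cosh(\lambda/\nu)},
\label{KK}\\
2\kappa(y)\cosh(y-\rmi\zeta/2)=m(y+\rmi\zeta).\label{km}
\end{eqnarray}
Thus $\mu$ and $K$ are the measure and the kernel function of the hyperbolic Ruijsenaars system with the coupling $g$. Introduce the operator
\begin{equation}
({\sf D}_\theta f)(\xi)=\sum_\eps\rme^{\rmi\theta\Sigma\eps}
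\prod_{j<k}\eps_j\eps_k\frac{\sinh(\xi_{jk}-\rmi\zeta\eps_{jk}/2)}{\sinh\xi_{jk}}\,
f(\xi+\rmi\zeta\eps).
\end{equation}
Up to an overall shift of $\xi$, it is the generating function of the Macdonald operators of this system. By (\ref{cols}) and (\ref{KK}),
\begin{equation}\label{ZD}
\frac{Z_\theta(\lambda;\xi)}{\prod_{j,k}\cosh((\lambda_j-\xi_k)/\nu)}
=K(\lambda,\xi)\,{\sf D}_\theta K(\lambda,\xi),
\end{equation}
where ${\sf D}_\theta$ acts on $\xi$.

We use the wave functions of Halln\"as and Ruijsenaars \cite{HR} and the theorems of Belousov, Derkachov, Kharchev and Khoroshkin \cite{BDKK2,BDKK3}, which apply since $0<g<\pi$. Our spectral variable $y\in\R^n$ is theirs multiplied by $2\pi\zeta$. The functions $\Psi_y(\xi)$ are symmetric and analytic for $|\im\xi_j|<3\zeta/2$. A common shift of all $\xi_j$ by $a$ multiplies them by $\rme^{\rmi a\Sigma y/\zeta}$, and a common shift of all $y_j$ multiplies them by $\rme^{\rmi a\Sigma\xi/\zeta}$. They satisfy
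\begin{eqnarray}
{\sf D}_\theta\Psi_y=\prod_j2\cosh(y_j-\rmi\theta)\;\Psi_y,\label{eigD}\\
\int\rme^{\rmi s(\Sigma\xi-\Sigma\lambda)/\zeta}K(\lambda,\xi)\Psi_y(\lambda)\mu(\lambda)\,\rmd^n\lambda
=c_n\prod_j\kappa(y_j-s)\;\Psi_y(\xi),\label{eigQ}
\end{eqnarray}
where $s$ is real, $c_n>0$, and the integral converges absolutely. Finally, the transform $f\mapsto\int f\Psi_y\,\mu\,\rmd^n\lambda$ is unitary from symmetric functions in $L^2(\mu)$ to $L^2(\hat\mu)$, for a positive measure $\hat\mu$ invariant under common shifts of the $y_j$.

Take $\alpha=-\rmi s/\zeta$. By (\ref{ZD}), the integral (\ref{T}) is the scalar product in $L^2(\mu)$ of $K(\lambda,0)$ and $\rme^{\alpha\Sigma\lambda}({\sf D}_\theta K)(\lambda,0)$. Both functions are square integrable, because $|K(\lambda)|\le c\,\rme^{-(1/\nu-1)|\re\lambda|/2}$ on closed substrips of $|\im\lambda|<3\zeta/2$. Relation (\ref{eigQ}) extends analytically in $\xi$ to this strip, so we may apply ${\sf D}_\theta$ under the integral. The value at $\xi=0$ is taken as the mean over a small circle $\xi=z(1,2,\dots,n)$, on which the coefficients of ${\sf D}_\theta$ are regular. Then (\ref{eigD}) and the Parseval identity give, for purely imaginary $\alpha$,
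\begin{equation}\label{spec}
\fl
T_n(\theta,\alpha)=\int\prod_j2\kappa(y_j)\,\kappa(y_j-\rmi\alpha\zeta)
\cosh(y_j-\rmi\alpha\zeta-\rmi\theta)\;{\cal M}(\rmd y).
\end{equation}
The measure $\cal M$ is a positive multiple of $|\Psi_y(0)|^2\hat\mu(\rmd y)$. It does not depend on $\theta$ or $\alpha$, and it is invariant under common shifts.

The standard integral representation of $S$ reads
\begin{equation}\label{Sint}
\fl
\log S_a(y)=\int_0^\infty\left[\frac{\sinh(\pi+2\zeta-2a)t\,\cos2yt}{\sinh2\zeta t\,\sinh\pi t}
-\frac{\pi+2\zeta-2a}{2\pi\zeta t}\right]\frac{\rmd t}t .
\end{equation}
It implies that
\begin{equation}
\fl
\Gamma(y)\equiv\log\frac{2\kappa(y)\cosh y}{m(y)}
=\int_0^\infty(\cosh\zeta t-1)\left(2+\frac1{\cosh\zeta t}\right)\frac{\cos2yt}{t\sinh\pi t}\,\rmd t .
\end{equation}
The term with the constant $2$ gives the positive function $-\log[1-\sin^2(\zeta/2)/\cosh^2y]$. The other term is the convolution of this function with $1/(2\zeta\cosh(y/\nu))$. Therefore
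\begin{equation}\label{Gamma}
\Gamma(y)\ge c\,\rme^{-|y|/\nu}>0 .
\end{equation}

Now put $\theta=\zeta/2$ in (\ref{spec}). By (\ref{km}),
\begin{equation}\label{spec2}
T_n(\zeta/2,\alpha)=\int\prod_j\kappa(y_j)\,m\bigl(y_j+\rmi\zeta(1-\alpha)\bigr)\,{\cal M}(\rmd y).
\end{equation}
The function $m(y+z)$ is analytic for $|\im z|<\zeta+g/2$, where it is locally uniformly $O(m(y))$. By (\ref{Gamma}), $\int\prod\kappa m\,\rmd{\cal M}\le T_n(0,0)<\infty$. Both sides of (\ref{spec2}) are therefore analytic near the strip $0\le\re\alpha\le1$, and the identity holds there. In particular, $P(n)=\int\prod\kappa m\,\rmd{\cal M}$.

At $\alpha=1+\rmi s$ we shift all $y_j$ by $a=-\zeta s/4$. The one-body factor becomes the positive function $\kappa(y+a)\,m(y-3a)$. By (\ref{Sint}), the logarithmic derivatives of $\kappa$ and $m$ tend to $\mp3/2$ and $\mp1/2$ as $y\to\pm\infty$. The errors are $O(\rme^{-|y|/\nu})$, since the nearest poles of the integrands are at $t=\pm\rmi/2\nu$. The limits cancel in the derivative of $\log[\kappa(y+a)m(y-3a)]$ with respect to $a$. Together with (\ref{Gamma}) this gives
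\begin{equation}
\kappa(y+a)\,m(y-3a)\le\kappa m\,\rme^{c|s|\Gamma}=(\kappa m)^{1-c|s|}\,(2\kappa^2\cosh y)^{c|s|}.
\end{equation}
The H\"older inequality now yields (\ref{holder}).

\section{Asymptotics of the emptiness formation probability}

It remains to carry the estimates from the region of convergence of (\ref{gas}) to the physical point. We use a standard consequence of the maximum principle. Let $v_n$ be subharmonic near the closure of a rectangle or of a vertical strip, each with at most quadratic growth. Suppose that on the boundary $v_n(z)\le c(1+|z|^2)$ uniformly in $n$, and $\limsup v_n\le0$ pointwise. Then $\limsup v_n\le0$ inside. If, moreover, $\liminf v_n(z_0)\ge0$ at one interior point, then
\begin{equation}\label{two}
\liminf_{n\to\infty}\,\max_{\cal I}v_n\ge0
\end{equation}
for every nondegenerate closed segment $\cal I$ in the interior. Indeed, $v_n(z_0)$ is at most the mean of $v_n$ with respect to the harmonic measure of the domain slit along $\cal I$. The slit has positive harmonic measure, and Fatou's lemma applies to the rest of the boundary.

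First take
\begin{equation}
v_n(h)=\ell^{-1}\log|F_n(h,0)|-\re\Lambda(h,0)
\end{equation}
on a rectangle $|\re h|\le1$, $|\im h|\le\Theta_1$, where $\zeta/2<\Theta_1<\pi/2$. The boundary conditions follow from (\ref{upper}) and (\ref{complex}), and $v_n(0)\to0$ by (\ref{zero}). Apply (\ref{two}) to the segment from $\rmi\zeta/2$ to $\rmi(\zeta/2+\delta)$. By (\ref{mono}), the function $F_n(h,0)$ is largest at the lower end of this segment. Letting $\delta\to0$, we obtain
\begin{equation}\label{point}
C^{n^2}T_n(\zeta/2,0)=F_n(\rmi\zeta/2,0)\ge n^{\Lambda(\rmi\zeta/2,0)-o(1)}.
\end{equation}

Next consider the line $\theta=\zeta/2$. By (\ref{Lambda}), the exponent along it is
\begin{equation}
\Lambda\bigl(\rmi\zeta(1+\alpha)/2,\,2\nu\alpha\bigr)=-\gamma+\case12\tau\nu^2(\alpha-1)^2,
\end{equation}
with $\gamma$ given by (\ref{Cgamma}). This expression has the same symmetry (\ref{refl}) as $T_n$. Fix $0<\alpha_0<1/\nu-1$, and take
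\begin{equation}
v_n(\alpha)=\ell^{-1}\log\bigl|C^{n^2}T_n(\zeta/2,\alpha)\bigr|+\gamma-\case12\tau\nu^2\re(\alpha-1)^2
\end{equation}
on the strip $-\alpha_0\le\re\alpha\le2+\alpha_0$. On the left edge formula (\ref{TF}) is valid, and $\im h=\zeta(1-\alpha_0)/2$ lies between $0$ and $\pi/2$. So the boundary conditions hold there, by (\ref{upper}) and (\ref{complex}). On the right edge they hold by (\ref{refl}). Hence $\limsup v_n(1)\le0$, that is,
\begin{equation}\label{up}
C^{n^2}P(n)\le n^{-\gamma+o(1)}.
\end{equation}

By (\ref{point}), $\liminf v_n(0)\ge0$. Apply (\ref{two}) to the segment from $1$ to $1+\rmi\delta$. It gives numbers $s_n\in[0,\delta]$ such that
\begin{equation}
C^{n^2}T_n(\zeta/2,1+\rmi s_n)\ge n^{-\gamma-c\delta^2-o(1)}.
\end{equation}
Substitute this in (\ref{holder}), and recall that $C^{n^2}T_n(0,0)\le n^c$ by (\ref{zero}). We find $C^{n^2}P(n)\ge n^{-\gamma-c\delta-o(1)}$. Since $\delta$ is arbitrary, this bound and (\ref{up}) prove formula (\ref{main}), the main result of the paper.

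\section{Conclusion}

We have established the Gaussian rate and the power-law exponent conjectured in \cite{KLNS} for every $-1<\Delta<0$. The exponent arises as a sum of two contributions. The fluctuations of the untwisted gas give the power $-1/12+2\nu^2/3(1-\nu)$ of $n$, and the twists give the power $-\nu^2/(1-\nu)$. Along the way we obtained the positive spectral representation (\ref{spec2}) for the EFP in terms of the Ruijsenaars system.

The assumption $\Delta<0$ entered through the inequality $r_+<1$, which makes the auxiliary Gaussian fields real, and through the decay rates in Section 6. Our proof therefore does not cover $\Delta>0$. For $\Delta<0$, the existence and the value of the amplitude $\lim P(n)C^{n^2}n^\gamma$ remain open. Its existence would require estimates (\ref{zero}) and (\ref{complex}) to be sharpened from $n^{o(1)}$ to constant factors.

\section*{References}
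\begin{thebibliography}{99}
\bibitem{KIEU} Korepin V E, Izergin A G, Essler F H L and Uglov D B 1994 {\it Phys. Lett. A} {\bf 190} 182
\bibitem{JM} Jimbo M and Miwa T 1996 {\it J. Phys. A} {\bf 29} 2923
\bibitem{KMT} Kitanine N, Maillet J M and Terras V 2000 {\it Nucl. Phys. B} {\bf 567} 554
\bibitem{KMST1} Kitanine N, Maillet J M, Slavnov N A and Terras V 2002 {\it Nucl. Phys. B} {\bf 641} 487
\bibitem{Koz} Kozlowski K K 2018 {\it Commun. Math. Phys.} {\bf 357} 1009
\bibitem{STN} Shiroishi M, Takahashi M and Nishiyama Y 2001 {\it J. Phys. Soc. Japan} {\bf 70} 3535
\bibitem{RS} Razumov A V and Stroganov Yu G 2001 {\it J. Phys. A} {\bf 34} 3185
\bibitem{KMST2} Kitanine N, Maillet J M, Slavnov N A and Terras V 2002 {\it J. Phys. A} {\bf 35} L385
\bibitem{KMST3} Kitanine N, Maillet J M, Slavnov N A and Terras V 2002 {\it J. Phys. A} {\bf 35} L753 (hep-th/0210019)
\bibitem{KLNS} Korepin V E, Lukyanov S, Nishiyama Y and Shiroishi M 2003 {\it Phys. Lett. A} {\bf 312} 21
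\bibitem{AK} Abanov A G and Korepin V E 2002 {\it Nucl. Phys. B} {\bf 647} 565
\bibitem{AKh} Abanov A G and Khanikati B A 2026 arXiv:2611.21581
\bibitem{CNS} Crawford N, Ng S and Starr S 2016 {\it Commun. Math. Phys.} {\bf 345} 881
\bibitem{I} Izergin A G 1987 {\it Sov. Phys. Dokl.} {\bf 32} 878
\bibitem{BPZ} Bogoliubov N M, Pronko A G and Zvonarev M B 2002 {\it J. Phys. A} {\bf 35} 5525
\bibitem{BB} Borcea J and Br\"and\'en P 2008 {\it Duke Math. J.} {\bf 143} 205
\bibitem{BO} Geronimo J S and Case K M 1979 {\it J. Math. Phys.} {\bf 20} 299; Borodin A and Okounkov A 2000 {\it Integr. Equ. Oper. Theory} {\bf 37} 386; B\"ottcher A 2001 {\it Integr. Equ. Oper. Theory} {\bf 41} 123
\bibitem{Kac} Kac M 1954 {\it Duke Math. J.} {\bf 21} 501
\bibitem{Lub} Lubinsky D S 2009 {\it Ann. Math.} {\bf 170} 915
\bibitem{Joh} Johansson K 1998 {\it Duke Math. J.} {\bf 91} 151
\bibitem{LW} Landau H J and Widom H 1980 {\it J. Math. Anal. Appl.} {\bf 77} 469
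\bibitem{War} Warnaar S O 2008 {\it Compos. Math.} {\bf 144} 271
\bibitem{HR} Halln\"as M and Ruijsenaars S 2014 {\it Int. Math. Res. Not.} {\bf 2014} 4400
\bibitem{BDKK2} Belousov N, Derkachov S, Kharchev S and Khoroshkin S 2023 Baxter operators in Ruijsenaars hyperbolic system II. Bispectral wave functions, arXiv:2303.06382
\bibitem{BDKK3} Belousov N, Derkachov S, Kharchev S and Khoroshkin S 2023 Baxter operators in Ruijsenaars hyperbolic system III. Orthogonality and completeness of wave functions, arXiv:2307.16817
\end{thebibliography}

\end{document}
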